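# The exponential bricklayers' process with arbitrary jumps: Markov shock dynamics, an exact solution and limit laws

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balázs showed that product measures of the exponential bricklayers' process evolve as a Markov system of random walking shocks, provided the density profile decreases in integer steps. We remove both restrictions. For every profile with finitely many jumps, of any signs and real sizes, the law at time $t$ is a mixture of explicit measures indexed by a Markov process. For an upward jump we also compute the law of every column height at every time. We deduce GUE Tracy–Widom fluctuations in the rarefaction fan, GOE² fluctuations at its edges, the Baik–Rains law in equilibrium, and the limit law at a shock of any size.

## 1. Introduction

### 1.1 The model and previous results

Fix $\beta>0$ and put $q=e^{-\beta}$, $Q=e^{\beta}$ and $r(z)=Q^{z-1/2}$. A configuration consists of integer heights $(h_i)_{i\in\mathbb Z}$, with increments $\omega_i=h_{i-1}-h_i$. If $T_i$ raises $h_i$ by one, the generator is
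$$L=L_++L_-,\qquad L_\pm=\sum_i r(h_{i\mp1}-h_i)(T_i-1).$$
The process was constructed in [BRSS]. Write $P_t$ for its semigroup. Let
$$\Theta(y)=\sum_{k\in\mathbb Z}q^{k^2/2}y^k=(q;q)_\infty(-q^{1/2}y;q)_\infty(-q^{1/2}/y;q)_\infty,\qquad \mu^\theta(k)=\frac{q^{k^2/2}e^{\theta k}}{\Theta(e^\theta)},$$
and let $\varrho(\theta)$ be the mean of $\mu^\theta$. The law of i.i.d. $\mu^\theta$ increments is stationary [BRSS, Theorem 2.8].

A *profile* is a real sequence $\underline\theta$ with $\theta_i=\theta_L$ for $i\ll0$ and $\theta_i=\theta_R$ for $i\gg0$. Its jump sizes are $s_i=(\theta_i-\theta_{i+1})/\beta$. Put $\mu^{\underline\theta}=\bigotimes_i\mu^{\theta_i}$, with the normalization $h_0=0$. The *Riemann profile* equals $\theta_L$ for $i\le0$ and $\theta_R$ for $i\ge1$. Its measure is denoted $\mu^{L,R}$.

The main theorem of Balázs [B04] is the formal equation
$$\frac{d}{dt}\mu^{\underline\theta}=\sum_i(e^{\theta_i}-e^{\theta_{i+1}})(\mu^{\underline\theta+\beta \mathbf e_{i+1}}-\mu^{\underline\theta})+\sum_i(e^{-\theta_{i+1}}-e^{-\theta_i})(\mu^{\underline\theta-\beta \mathbf e_i}-\mu^{\underline\theta}).\tag{1}$$
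Call a profile *integral* if every $s_i$ is a nonnegative integer. In that case (1) describes interacting random walks. Otherwise negative coefficients appear, and [B04] leaves their interpretation open.

The best later results that I know of are the following.

* Balázs, Farkas, Kovács and Rákos [BFKR] identified the walkers with second class particles, and Balázs [B26] added boundaries. Both results require integral profiles.
* Balázs, Komjáthy and Seppäläinen [BKS] proved that in equilibrium the height variance along a characteristic has order $t^{2/3}$. They obtained no limit law on that scale. Off the characteristic, equilibrium fluctuations are Gaussian [B03].

According to [B26], no integrable or duality structure was known for this model.

### 1.2 Markov dynamics for every profile

Let $\Phi(k)=(q^{k+1};q)_\infty$, with $\Phi(\infty)=1$. This is a distribution function on $\mathbb Z$ that vanishes for $k<0$, and
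$$\Phi(k-1)=(1-q^k)\Phi(k).\tag{2}$$
A *$q$-geometric* variable with parameter $p\in(0,1)$ takes the value $k\ge0$ with probability $(p;q)_\infty p^k/(q;q)_k$. This probability is proportional to $p^k\Phi(k)$.

A *dual state* $\xi=(n,g)$ consists of finitely many *walkers*, with $n_i$ at column $i$, and a *wall* $g\in(\mathbb Z\cup\{-\infty\})^{\mathbb Z}$ satisfying $g_i\le C(1+|i|)$ for some $C$. Set
$$D(h;\xi)=\prod_i q^{n_ih_i}\,\Phi(h_i-g_i).$$
The *reference process*, with expectation $\mathbf E_\xi$, has two kinds of moves:

* a walker moves from $i$ to each neighbour at rate $r(n_i)-r(0)$;
* $g_j$ increases by one at rate $\sum_{i=j\pm1}r(n_i+g_i-g_j)$.

Section 2 constructs it, including entrance from $-\infty$. Put
$$\Gamma(n)=2\sum_i(r(n_i)-r(0)),\qquad \Lambda=2\sinh\theta_L-2\sinh\theta_R.$$

Given a profile, let $n_i^0=\max(\lceil s_i\rceil,0)$ and $\epsilon_i=n^0_i-s_i\ge0$. Let $\mathsf m$ be the σ-finite measure on heights under which $\omega\sim\mu^{L,R}$ and $h_0\in\mathbb Z$ has weight $e^{(\theta_L-\theta_R)h_0}$. We consider dual states with $\sum n_i=\sum n_i^0$.

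Let $W(\xi)$ be the total mass of $D(h;\xi)\mathsf m(dh)$, and let $\nu_\xi$ be the law of the increments under this measure after normalization. For integral profiles we take $g\equiv-\infty$. The measure is then invariant under vertical shifts, and we first restrict it to $\{h_0=0\}$. Let $\mathcal S=\{\xi:0<W(\xi)<\infty\}$.

**Theorem 1.** Let $\underline\theta$ be any profile.

**(a)** Sample $h$ from $\mu^{\underline\theta}$. Where $\epsilon_i>0$, set $g_i=h_i-G_i$, with independent $q$-geometric $G_i$ of parameter $q^{\epsilon_i}$. Elsewhere set $g_i=-\infty$. Then $\xi_0=(n^0,g)\in\mathcal S$ and $\mu^{\underline\theta}=\mathbb E\,\nu_{\xi_0}$.

**(b)** The formula
$$P_t^*(\xi,d\xi')=\frac1{W(\xi)}\mathbf E_\xi\Big[e^{\int_0^t(\Gamma(n(u))-\Lambda)du}\,W(\xi(t));\ \xi(t)\in d\xi'\Big]$$
defines a Markov transition function on $\mathcal S$, and
$$\nu_\xi P_t=\int P_t^*(\xi,d\xi')\,\nu_{\xi'}\qquad(t\ge0).$$
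Hence $\mu^{\underline\theta}P_t=\mathbb E\,\nu_{\xi_t}$, where $\xi_t$ is the $P^*$-process started from $\xi_0$.

**(c)** For integral profiles, the $\nu_\xi$ are the product measures in (1), and $P^*$ has exactly the jump rates in (1).

Thus negative coefficients are eliminated by enlarging the family of product measures with a wall.

### 1.3 Exact solution and limit laws

Write $\alpha=e^{\theta_L}$ and $\gamma=e^{-\theta_R}$.

**Theorem 2.** Start from $\mu^{L,R}$ with $\theta_L<\theta_R$. Let $x\ge0$, $t>0$ and $\alpha<R_1<R_2<1/\gamma$. Define
$$f(y)=e^{t(1/y-y)}\,\Theta(y)^x\,\frac{(\gamma y;q)_\infty}{(\alpha/y;q)_\infty},$$
$$K(i,j)=\frac1{(2\pi \mathrm i)^2}\oint_{|u|=R_1}\int_{R_2+\mathrm i\mathbb R}\frac{f(u)}{f(v)}\,\frac{u^{i-1}}{v^{j}}\,\frac{dv\,du}{v-u}.\tag{3}$$
Then $K$ is the kernel of a determinantal point process $\mathcal X\subset\mathbb Z$ that has a largest point. Let $G$ be an independent $q$-geometric variable of parameter $\alpha\gamma$. For all $\zeta>0$,
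$$\mathbb E\,\frac1{(-\zeta q^{-h_x(t)-G};q)_\infty}=\mathbb E\prod_{k\in\mathcal X}\frac1{1+\zeta q^{-k}}=\det\Big(\delta_{ij}-\frac{\zeta K(i,j)}{\zeta+q^{i}}\Big)_{i,j\in\mathbb Z}.\tag{4}$$

The determinant is understood as its Fredholm series. As a function of $\log_q\zeta$, the left side is the distribution function of $h_x(t)$ plus independent noise with exponential tails. It therefore determines the law of $h_x(t)$. Negative $x$ is covered by the reflection $h_i\mapsto h_{-i}$, which sends $(\theta_L,\theta_R)$ to $(-\theta_R,-\theta_L)$.

Define
$$V(\theta)=\frac{2\sinh\theta}{\varrho'(\theta)},\qquad c(\theta)=2\cosh\theta-V(\theta)\varrho(\theta),\qquad \sigma(\theta)^3=\tfrac12\varrho'(\theta)V'(\theta).$$
Here $V$ is the characteristic speed. We show in Section 6 that $\sigma>0$.

**Theorem 3.** Start from $\mu^{\underline\theta}$ for any profile.

**(a)** Suppose $\theta_L\le\theta\le\theta_R$, and let $x_t$ be $V(\theta)t$ rounded away from zero. Then
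$$\lim_{t\to\infty}\mathbb P\Big(\frac{h_{x_t}(t)-c(\theta)t}{\sigma(\theta)t^{1/3}}\le s\Big)=\begin{cases}F_{\rm GUE}(s),&\theta_L<\theta<\theta_R,\\ F_{\rm GOE}(s)^2,&\theta_L=\theta<\theta_R\ \text{ or }\ \theta_L<\theta=\theta_R,\\ F_{\rm BR}(s),&\theta_L=\theta=\theta_R,\end{cases}$$
where $F_{\rm BR}$ is the Baik–Rains distribution.

**(b)** Suppose $\theta_L>\theta_R$, and let $v=2(\cosh\theta_L-\cosh\theta_R)/(\varrho(\theta_L)-\varrho(\theta_R))$. Then
$$t^{-1/2}\big(h_{\lfloor vt\rfloor}(t)-(2\cosh\theta_L-v\varrho(\theta_L))t\big)\Rightarrow\max(N_L,N_R),$$
where $N_L,N_R$ are independent centred Gaussians with variances $\varrho'(\theta_L)|V(\theta_L)-v|$ and $\varrho'(\theta_R)|V(\theta_R)-v|$.

**Sources of ideas.** The walker part of the duality is analogous to the $q$-TASEP duality of [BCS]. The path process in Section 4 is the deformed polynuclear growth model of [ABW], with sources and sinks as in [DL]. Lemma 7 is a Yang–Baxter type relation in the spirit of [PS]. The continuation in Lemma 9 follows an idea of [A], and the use of a random shift $G$ goes back to [BR]. External theorems are stated where they are used.

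## 2. Construction and locality

Give each column a unit Poisson process on $\mathbb R_+^2$. The column jumps at time $u$ if it has a point $(u,y)$ with $y$ below its current rate. Let $h^N$ be the process on $|i|\le N$ in which missing neighbours contribute rate zero.

A column's rate increases with its neighbours' heights. So this coupling preserves order, commutes with vertical shifts, and makes $h^N$ increasing in $N$. The limit is the process of [BRSS], because their frozen-boundary approximations lie between successive $h^N$.

The basic identity is
$$L_\pm Q^{h_i}=c_0Q^{h_{i\mp1}},\qquad c_0=Q^{1/2}-q^{1/2}.\tag{5}$$
If $h_i(0)\le C(1+|i|)$, then stopping and Gronwall's inequality give $\mathbb E Q^{h^N_i(t)}\le C_tQ^{C|i|}$, uniformly in $N$. Hence there is no explosion. By Borel–Cantelli, a linear upper bound persists.

Given the walkers' paths, construct the wall in the same way. The same bounds hold, because its rates are larger by at most the factor $Q^{\sum n_i}$. In finite volume, define the evolution of data with entries $-\infty$ as the decreasing limit over finite data. Then take the increasing limit in $N$. The finite-volume solution maps are continuous along decreasing sequences and along bounded increasing sequences. Both limits therefore preserve the flow property, so the reference process is Markov.

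**Lemma 4 (locality).** Let $|h_i(0)|\le C(1+|i|)$. Run either $L$, or $L_-$ up to a fixed time and $L_+$ afterwards. Let $\tilde h^N$ be a process on $|i|\le N$, started from $h(0)$, whose columns $|i|<N$ follow this rule. Suppose its two end columns are adapted and nondecreasing, with $\mathbb E Q^{\tilde h^N_{\pm N}(t)}\le e^{C'N}$. Then $\mathbb P(\tilde h^N_x(t)\ne h_x(t))\to0$ for each $x$.

*Proof.* We have $\tilde h^N\ge h^{N-1}$. Put $d_i(u)=\mathbb E(Q^{\tilde h_i^N(u)}-Q^{h_i^{N-1}(u)})$, where $h^{N-1}_{\pm N}=-\infty$. By (5), all $d_i$ are at most $e^{C''N}$ on $[0,t]$, and $d_i(u)\le c_0\int_0^u(d_{i-1}+d_{i+1})$ for $|i|<N$. Iterating gives
$$d_x(t)\le e^{C''N}\frac{(2c_0t)^{N-|x|}}{(N-|x|)!}\to0.$$
A discrepancy at $x$ contributes at least $(Q-1)Q^{h_x(0)}$, and $h_x^{N-1}(t)\uparrow h_x(t)$. ∎

## 3. Proof of Theorem 1

Let $\check h$ be the process for which $-\check h$ is the bricklayers' process, and let $\check P_t$ be its semigroup.

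**Lemma 5 (duality).** If $|h_i|\le C(1+|i|)$, then for every dual state $\xi$,
$$\mathbb E_h D(\check h(t);\xi)=\mathbf E_\xi\big[e^{\int_0^t\Gamma(n(u))du}D(h;\xi(t))\big].$$

*Proof.* First work on $[-N,N]$ with finite $g$, and set $D=0$ once a walker leaves this interval. Column $i$ of $\check h$ drops at rate $\sum_{j\sim i}r(h_i-h_j)$. By (2), a drop multiplies $D$ by $Q^{n_i}(1-q^{h_i-g_i})$. Thus the generator of $\check h$ sends $D$ to
$$q^{1/2}\sum_i\sum_{j\sim i}\big[(Q^{n_i}-1)Q^{h_i-h_j}-Q^{n_i+g_i-h_j}\big]D.$$
Moving a walker from $i$ to $j$ multiplies $D$ by $Q^{h_i-h_j}$. So the first terms are the walkers' generator plus $\Gamma$, applied to $D$. Raising $g_j$ changes $D$ by $-Q^{g_j-h_j}D$. So the second terms are the wall's generator applied to $D$.

Now $\check h$ decreases, $g$ increases, and $D=0$ unless $g\le \check h$. Only the finitely many configurations between $g(0)$ and $h$ therefore matter. The generator identity is an identity of finite matrices, and it exponentiates.

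Monotone convergence allows entries $g_i=-\infty$. It remains to let $N\to\infty$. If $g\equiv-\infty$, both sides converge monotonically. The limit is finite, since $h$ grows at most linearly and the number of walker jumps is dominated by a Poisson variable. This case supplies dominating functions for general $g$, where the products of $\Phi$'s decrease to the corresponding infinite products. ∎

**Lemma 6 (time reversal).** $\mathsf m(dh)P_t(h,dh')=e^{-\Lambda t}\,\mathsf m(dh')\check P_t(h',dh)$.

*Proof.* The marginal of $\mathsf m$ on $[-N,N]$ is proportional to
$$\mathsf m_N(h)=e^{\theta_Lh_{-N}-\theta_Rh_N}\prod_{i=-N+1}^Nq^{\omega_i^2/2}.$$
In the forward process, replace the missing rate contributions at the left and right ends by $e^{\theta_L}$ and $e^{-\theta_R}$. In the backward process use $e^{-\theta_L}$ and $e^{\theta_R}$.

Suppose column $i$ has forward rate $a+b$, the sum of its left and right contributions. Direct calculation gives $\mathsf m_N(h+\mathbf e_i)=ab\,\mathsf m_N(h)$. Since $r(z)r(1-z)=1$, the reverse move has rate $1/a+1/b$. So the two fluxes agree.

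In every state, the total forward rate exceeds the total backward rate by $\Lambda$. Comparing the densities of a path and its reversal proves the identity in finite volume.

Now fix the values of $h$ and $h'$ on a finite window containing $0$, and let $N\to\infty$ using Lemma 4. Its moment hypothesis follows from Gronwall's inequality for $\sum_iQ^{h_i}$, and likewise for $-\check h$. These cylinder events determine the measures. ∎

*Proof of Theorem 1.* (a) Summation by parts shows that $\prod_iq^{s_ih_i}\mathsf m(dh)$ is a constant times the product of $\mu^{\underline\theta}$ and counting measure for $h_0$. This proves (a) for integral profiles.

Otherwise, the joint law of $(h,g)$ is proportional to the restriction to $\{h_0=0\}$ of
$$D(h;n^0,g)\,\mathsf m(dh)\prod_{i:\epsilon_i>0}Q^{\epsilon_ig_i}.$$
This measure is invariant under simultaneous vertical shifts of $h$ and $g$. We may therefore fix one finite coordinate of $g$ instead of fixing $h_0$. It follows that $0<W(n^0,g)<\infty$, and that the conditional law of $\omega$, given $g$ modulo shifts, is $\nu_{(n^0,g)}$.

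(b) Let $\varphi\ge0$ be a function of the increments. Lemmas 6 and 5 and Tonelli's theorem give
$$\int D(h;\xi)P_t\varphi(h)\,\mathsf m(dh)=e^{-\Lambda t}\int\varphi\,\check P_tD(\cdot\,;\xi)\,d\mathsf m=\mathbf E_\xi\Big[e^{\int_0^t(\Gamma-\Lambda)du}\int\varphi\,D(\cdot\,;\xi(t))\,d\mathsf m\Big].$$
In the integral case the weighted measure on pairs $(h,h')$ is shift invariant. Restricting it to $h_0=0$ or to $h'_0=0$ gives the same mass, so the identity also holds with our convention for that case.

Taking $\varphi=1$ shows that $P_t^*$ has mass one and is carried by $\mathcal S$. The semigroup property follows from the Markov property of the reference process. General $\varphi$ gives the formula for $\nu_\xi P_t$.

(c) By the calculation in (a), $\nu_\xi=\mu^{\underline\vartheta}$, where $\underline\vartheta$ has jump sizes $n_i$. Moving a walker from $i$ to $i+1$ multiplies $W$ by $\mathbb E^{\underline\vartheta}Q^{\omega_{i+1}}=Q^{1/2}e^{\vartheta_{i+1}}$. The transformed rate is therefore
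$$(Q^{n_i}-1)e^{\vartheta_{i+1}}=e^{\vartheta_i}-e^{\vartheta_{i+1}}.$$
Similarly, the rate to the left is $(Q^{n_i}-1)e^{-\vartheta_i}=e^{-\vartheta_{i+1}}-e^{-\vartheta_i}$. ∎

## 4. Reduction to a process on paths

Fix $t$. A *path* is an integer-valued right-continuous function on $[0,t]$ with finitely many jumps, all equal to $+1$. We say that $B$ is *driven by* $A$ if, given $A$, it jumps at time $u$ at rate $r(A(u)-B(u))$. Write $\mathsf K_b\varphi(A)=\mathbb E\varphi(B)$ when $B(0)=b$.

We use the following form of Burke's theorem. Suppose $A$ is Poisson of rate $e^\theta$, and $A(0)-B(0)\sim\mu^\theta$ independently. Then $A-B$ is a stationary reversible birth–death chain, because $e^\theta\mu^\theta(z-1)=r(z)\mu^\theta(z)$. Hence $B-B(0)$ is Poisson of rate $e^\theta$ and is independent of $A(t)-B(t)$. By induction along a chain of driven paths, the final gaps are i.i.d. $\mu^\theta$ and are independent of the increments of the last path.

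Define a Markov operator $S_u$ on paths as follows. Select each jump strictly after $u$ independently with probability $1-q$. Raise the path by one from time $u$ until the first selected jump, or through time $t$ if none is selected. In particular, $S_0$ raises the initial value. Define the bounded generators
$$\mathcal G=(1-q)\int_0^t(S_u-1)\,du,\qquad \mathcal H=\mathcal G+\gamma(S_0-1).$$

**Lemma 7.** On bounded measurable functions,
$$\mathsf K_bS_0=\mathsf K_{b+1},\qquad \big[\mathcal G+r(b-A(0))(S_0-1)\big]\mathsf K_b=\mathsf K_b\mathcal G.$$

*Proof.* A driven path one unit above $B$ has $q$ times the jump rate of $B$. Couple it so that it accompanies each jump of $B$ with probability $q$, and otherwise merges with $B$. Thus applying $S_u$ to $B$ amounts to restarting it at time $u$ from $B(u)+1$. This proves the first identity.

Fix $A$ and $\varphi$. Given the history of $B$ up to time $u$, let $U_u$ be the expectation of $\varphi$ when the future is driven by $A$. Let $\tilde U_u$ be the expectation when the future is driven by $S_uA$. A superscript $+$ means that an extra jump at time $u$ is first appended to the history. Then
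$$\mathbb E\tilde U_u=S_u\mathsf K_b\varphi(A),\qquad \mathbb EU_u^+=\mathsf K_bS_u\varphi(A).$$

Put $\ell_u=r(A(u)-B(u))$ and $M_u=(\tilde U_u-U_u)/\ell_u$. At a jump time of $A$ we have $\tilde U_{u-}-U_{u-}=q(\tilde U_u-U_u)$ and $\ell_{u-}=q\ell_u$. So $M$ does not jump there. Between jumps, the backward equations are
$$\partial_uU=-\ell(U^+-U),\qquad\partial_u\tilde U=-Q\ell(\tilde U^+-\tilde U).$$
At rate $\ell$, the path $B$ jumps and $M$ becomes $Q(\tilde U^+-U^+)/\ell$. The total drift of $M$ is therefore
$$-Q(\tilde U^+-\tilde U)+(U^+-U)+Q(\tilde U^+-U^+)-(\tilde U-U)=(Q-1)(\tilde U-U^+).$$

We have $M_t=0$ and $|M_u|\le CQ^{B(t)}$. This bound is integrable, because $B$ has bounded rate. Hence
$$0=M_0+(Q-1)\int_0^t(S_u\mathsf K_b-\mathsf K_bS_u)\varphi(A)\,du.$$
Multiply by $q$ and use $q/\ell_0=r(b-A(0))$. ∎

**Proposition 8.** Obtain $A_0$ by running $\mathcal H$ for time $t$ from a rate-$\alpha$ Poisson path with initial value $0$. For $k\ge1$, let $A_k$ be driven by $A_{k-1}$, with independent gaps $A_{k-1}(0)-A_k(0)\sim\mu^{\theta_R}$. Then under $\mu^{L,R}$ we have $h_x(t)\overset d=A_x(t)$ for every $x\ge0$.

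*Proof. Step 1: splitting the generator.* Work on a ring of $2N+1$ columns. Put $Z_i=Q^{h_i}$ and $\partial_i=Z_i^{-1}(T_i-1)$, so that $L_\pm=q^{1/2}\sum_i Z_{i\mp1}\partial_i$. The operators $Z_{i-1}\partial_i$ and $Z_{j+1}\partial_j$ commute unless $j=i-1$. In that case their commutator is
$$(T_{i-1}-1)(QT_i-1)-(T_i-1)(QT_{i-1}-1)=(Q-1)(T_{i-1}-T_i).$$
Summing over $i$ gives $[L_+,L_-]=0$.

Heights only increase, so transitions from $h$ to $h'$ involve only the finitely many states between them. The commutation therefore exponentiates, and $e^{tL}=e^{tL_-}e^{tL_+}$. By Lemma 4, the same holds on $\mathbb Z$. We may thus run $L_-$ for time $t$ (phase one) and then $L_+$ for time $t$ (phase two).

*Step 2: choice of boundary.* Take $N>x$, and attach a path $A$ to column $-N$. Initially, $A$ is $h_{-N}(0)$ plus an independent rate-$\alpha$ Poisson path.

In phase one, column $N$ jumps at rate $\gamma$. The path $A$ evolves with generator $\mathcal G+r(h_{-N+1}-A(0))(S_0-1)$, and $h_{-N}=A(0)$. In phase two, column $-N$ follows the resulting path $A$, and column $N$ is frozen.

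The number of jumps of $A$ is bounded by a Poisson variable of fixed mean that is independent of $A(0)$. Together with (5), this verifies the hypothesis of Lemma 4. It therefore suffices to prove the proposition for each of these finite systems.

By Burke's theorem on the right half, $h_0$ is a rate-$\gamma$ Poisson process during phase one. At the end of that phase, $\omega_1,\dots,\omega_N$ are i.i.d. $\mu^{\theta_R}$ and independent of the whole left half. It remains to show that the path of column $0$ in phase two has the law of $A_0$.

*Step 3: intertwining.* During phase one, $(A,h_{-N+1},\dots,h_0)$ is a nonexplosive jump process with generator
$$\mathcal L=\mathcal G+r(h_{-N+1}-A(0))(S_0-1)+\sum_{i=-N+1}^{-1}r(h_{i+1}-h_i)(T_i-1)+\gamma(T_0-1).$$
Given its final state, the phase-two path of column $0$ has kernel $\mathcal K=\mathsf K_{h_{-N+1}}\cdots\mathsf K_{h_0}$. Applying both identities of Lemma 7 at each column, from left to right, gives $\mathcal L\mathcal K=\mathcal K\mathcal H$.

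Hence $\mathcal Ke^{(t-u)\mathcal H}\varphi$, evaluated along phase one at time $u$, is a bounded martingale. By Burke's theorem, $\mathcal K$ maps the initial law to a rate-$\alpha$ Poisson path started at $0$. Equating the martingale's expectations at $u=0$ and $u=t$ finishes the proof. ∎

## 5. Proof of Theorem 2

We describe a specialization of symmetric functions by the generating function $H(z)$ of its complete homogeneous functions. The Schur measure $\mathrm{SM}(H_1,H_2)$ gives a partition $\lambda$ the weight $s_\lambda(H_1)s_\lambda(H_2)/\Pi(H_1,H_2)$. Put
$$\psi(k)=\frac1{(-\zeta q^{-k};q)_\infty},\qquad\Psi(\lambda)=\prod_{j\ge1}\frac1{1+\zeta q^{-(\lambda_j-j+1)}}.$$
Both functions take values in $[0,1]$. In the limits of Schur measures below, the weights and normalizing constants converge, so the measures converge in total variation.

### 5.1 A layered model

Consider integer layers $Y_0\le\dots\le Y_N$ with parameters $a_1,\dots,a_N>0$. A *step with parameter $b>0$*, where $a_kb<1$ for all $k$, updates the layers in order. Let $d_k=Y_k-Y_{k-1}$ be the gaps before the step.

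* Layer $0$ jumps by one with probability $\alpha b/(1+\alpha b)$.
* Layer $k\ge1$ jumps with probability $q^{d_k}$ if layer $k-1$ jumped. Otherwise it jumps with probability $a_kbq^{d_k}$.

Starting from $Y\equiv0$, after steps $b_1,\dots,b_m$ we have
$$\mathbb E\psi(Y_N)=\mathbb E_{\mathrm{SM}(H_1,H_2)}\Psi,\qquad H_1(z)=\frac{\prod_k(-a_kz;q)_\infty}{(\alpha z;q)_\infty},\quad H_2(z)=\prod_j(1+b_jz).\tag{6}$$

This is Borodin's identity [Bo, Corollary 4.4], with both Macdonald parameters equal to $q$. In his notation, take $u_j=1/b_j$. Take column parameters $(s,\xi)=(-q^{l/2},q^{-l/2}/\alpha)$ for layer $0$ and $(q^{-l/2},q^{-l/2}/a_k)$ for layer $k$. His three jump probabilities are then
$$\frac{\alpha b(1-q^{Y_0+l})}{1+\alpha b},\qquad\frac{q^{d_k}-a_kbq^l}{1-a_kbq^l},\qquad\frac{a_kb(q^{d_k}-q^l)}{1-a_kbq^l},$$
and his height function is $m-Y_N$. To obtain (6), replace his $\zeta$ by $\zeta q^{-m}$, transpose the partition, and let $l\to\infty$.

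**Lemma 9.** Suppose $\alpha\gamma<1$. Start instead with independent $Y_0,d_1,\dots,d_N$, where $Y_0$ is $q$-geometric with parameter $\alpha\gamma$ and
$$\mathbb P(d_k=d)=\frac{q^{d(d-1)/2}(a_k\gamma)^d}{(q;q)_d\,(-a_k\gamma;q)_\infty}.\tag{7}$$
Then (6) holds with $H_2(z)$ replaced by $H_2(z)/(\gamma z;q)_\infty$.

*Proof.* Start from zero and first perform $J$ extra steps with parameters $b,bq,\dots,bq^{J-1}$, where $b$ is small. Put $b'=bq^J$. After these steps,
$$\mathbb Ez^{Y_0}=\frac{(-\alpha bz;q)_\infty(-\alpha b';q)_\infty}{(-\alpha b'z;q)_\infty(-\alpha b;q)_\infty}.\tag{8}$$

Condition on the trajectories of all layers below $k$, and fix $p\in\mathbb Z$. Suppose layer $k-1$ has height $y$ before the step with parameter $bq^j$. By (2), that step multiplies the conditional mean of $\Phi(p-Y_k)$ by $1-q^{p-y}$ if layer $k-1$ jumps, and by $1-a_kbq^{p+j-y}$ otherwise. Since $j-y$ counts the earlier steps without a jump, the product telescopes:
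$$\mathbb E[\Phi(p-Y_k)\mid\text{lower layers}]=\Phi(p-Y_{k-1})\frac{(a_kbq^p;q)_\infty}{(a_kb'q^{p-Y_{k-1}};q)_\infty}.\tag{9}$$

For $p\ge Y_{k-1}$, these equations form an invertible triangular system for the conditional law of $Y_k$. Hence the probability of a vector $Y$ is $\pi_Y(b,bq^J)$, where $\pi_Y(b,b')$ is a power series that does not depend on $J$. This probability is $O(b^{Y_N})$ for every $J$, because at each step the top layer jumps with probability $O(b)$. A homogeneous polynomial that vanishes on all lines $b'=q^Jb$ is zero. So $\pi_Y$ has no terms of total degree below $Y_N$.

Let $w(Y)\in[0,1]$ be the mean of $\psi$ at the top layer after steps $b_1,\dots,b_m$ from $Y$. Put $H_*(z)=(-bz;q)_\infty/(-b'z;q)_\infty$. By (6) and the branching rule,
$$\sum_Y\pi_Y(b,b')w(Y)=\frac{\sum_\kappa C_\kappa s_\kappa(H_*)}{\Pi(H_1,H_*)},\qquad C_\kappa=\frac{\sum_\lambda s_\lambda(H_1)s_{\lambda/\kappa}(H_2)\Psi(\lambda)}{\Pi(H_1,H_2)}.\tag{10}$$
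The skew Cauchy identity gives $0\le C_\kappa\le s_\kappa(H_1)$. Also, $s_\kappa(H_*)$ is a homogeneous polynomial of degree $|\kappa|$ in $(b,b')$. Both sides of (10) are thus formal power series. They agree on every line $b'=q^Jb$, so they agree identically.

Set $b=0$ and $b'=-\gamma$. Then (8) becomes the $q$-geometric generating function. By the finite $q$-binomial theorem, the law (7) satisfies
$$\mathbb E\Phi(p-d_k)=\Phi(p)/(-a_k\gamma q^p;q)_\infty,$$
so it solves (9). Both sides of (10) are now ratios of power series in $\gamma$ that converge for $|\gamma|<1/\alpha$, with denominators positive on $[0,1/\alpha)$. They therefore agree on that interval. ∎

### 5.2 Three limits

We apply Lemma 9 and take the following limits in order.

**Continuous time.** Take $m$ steps with $b_j=t/m$, and let $m\to\infty$. Layer $0$ becomes $G$ plus a rate-$\alpha$ Poisson path. Layer $k$ jumps spontaneously at rate $a_kq^{d_k}$, and it accompanies a jump of layer $k-1$ with probability $q^{d_k}$. All rates are bounded. The second specialization becomes $H_2(z)=e^{tz}/(\gamma z;q)_\infty$.

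**Many small layers.** Give layers $1,\dots,n$ the parameter $a=(1-q)t/n$. Up to an error $O(n^{-2})$ in total variation, uniformly in the path below it, such a layer behaves in one of three ways:

* With probability $\gamma t/n$, it has initial gap one and applies $S_0$ to that path.
* With probability $a\,du$, it makes one spontaneous jump at time $u$ and applies $S_u$.
* Otherwise it copies the path.

Its kernel is therefore $1+(t/n)\mathcal H+O(n^{-2})$. As $n\to\infty$, layer $n$ converges in total variation to $G+A_0$, while $(-az;q)_\infty^n\to e^{tz}$.

**Large layers.** Put $x$ further layers on top, each with $a=q^{1/2-M}$, where $M\in\mathbb N$. In terms of $\omega=M-d_k$, the spontaneous rate is exactly $r(\omega)$. The probability of accompanying a jump is $q^{M-\omega}$. The initial law (7) is proportional to $\mu^{\theta_R}(\omega)/(q;q)_{M-\omega}$ on $\omega\le M$, and it converges to $\mu^{\theta_R}$.

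As $M\to\infty$, the chance of any accompanying jump in these layers tends to zero. By Proposition 8, the final height of the top layer minus $xM$ converges in law to $G+h_x(t)$. Consequently
$$\mathbb E\psi(h_x(t)+G)=\lim_{M\to\infty}\mathbb E\prod_{k\in\mathcal X_M}\frac1{1+\zeta q^{-k}}.\tag{11}$$
Here $\mathcal X_M=\{\lambda_j-j+1-xM\}_{j\ge1}$ and $\lambda\sim\mathrm{SM}(H_1,H_2)$, with
$$H_1(z)=e^{tz}\,\frac{(-q^{1/2-M}z;q)_\infty^x}{(\alpha z;q)_\infty}.$$

### 5.3 The kernel

Okounkov's theorem [O] says that $\{\lambda_j-j+1\}$ is determinantal. Its kernel is the integral (3) with $H_1(1/y)/H_2(y)$ in place of $f(y)$, taken over circles $|u|<|v|$. This form applies when $H_1(1/y)$ is analytic and nonzero on and outside the inner circle, and $H_2(y)$ is analytic and nonzero on and inside the outer circle. For fixed $M$, such circles exist when $\gamma$ is small.

Shrink the $u$-circle to radius $R_1$, and open the $v$-circle into the line $R_2+\mathrm i\mathbb R$. No pole is crossed. The deformation is valid because $e^{tv}/(\gamma v;q)_\infty$ decays faster than any power in $\operatorname{Re}v\le R_2$. The resulting integrals and the correlation functions are analytic in $\gamma\in(0,1/R_2)$. So the formula holds on that whole interval.

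Shifting the points by $xM$ multiplies $H_1(1/y)$ by $y^{xM}$, and
$$y^M(-q^{1/2-M}/y;q)_\infty=q^{-M^2/2}(-q^{1/2}y;q)_M(-q^{1/2}/y;q)_\infty.$$
The constant cancels in (3). The remaining product converges to $\Theta(y)/(q;q)_\infty$, and it has modulus at least one for $\operatorname{Re}y>0$. By dominated convergence, the kernels $K_M$ of $\mathcal X_M$ converge pointwise to $K$. Moreover $|K_M(i,j)|\le CR_1^iR_2^{-j}$ for $i,j\ge0$, uniformly in $M$.

Thus $\mathcal X_M$ converges to a determinantal process $\mathcal X$ with kernel $K$, and $\mathcal X$ is bounded above. Restricting the product in (11) to $|k|\le l$ changes its mean by at most
$$\sum_{k<-l}\zeta q^{-k}+C\sum_{k>l}(R_1/R_2)^k,$$
uniformly in $M$. This proves the first equality in (4). Letting $\zeta\to\infty$ shows that $\mathcal X$ is almost surely nonempty.

The second equality in (4) is the expansion in correlation functions. It converges absolutely, because $\prod_{k<0}(1+\zeta q^{-k})<\infty$ and, by Hadamard's inequality, $\mathbb E\,2^{|\mathcal X\cap[0,\infty)|}<\infty$. ∎

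## 6. Proof of Theorem 3

Let $K_{\rm Ai}$ be the Airy kernel, and put
$$\phi_\delta(\eta)=e^{\delta^3/3-\delta\eta}-\int_0^\infty{\rm Ai}(\eta+y)e^{\delta y}dy.$$
We use the following published facts. Determinants are taken on $L^2(s,\infty)$.

* **(F1)** $\det(1-K_{\rm Ai})=F_{\rm GUE}(s)$ and $\det(1-K_{\rm Ai}-\phi_0\otimes{\rm Ai})=F_{\rm GOE}(s)^2$ (see [BBP]).
* **(F2)** For $\delta>0$, the function $F^\delta(s)=(1+\delta^{-1}\partial_s)\det(1-K_{\rm Ai}-\delta\phi_0\otimes\phi_\delta)$ is a distribution function, and $F^\delta\to F_{\rm BR}$ as $\delta\downarrow0$ [FSW, Section 2 and the proof of Theorem 2.2]. The law $F_{\rm BR}$ has mean zero [BR].
* **(F3)** In equilibrium with parameter $\theta$, $\operatorname{Var}h_{\lfloor V(\theta)t\rfloor}(t)=O(t^{2/3})$ [BKS, Corollary 2.2].

Couple $\mu^{\underline\theta}$ and $\mu^{L,R}$ so that only finitely many increments differ. The initial heights are then at finite uniform distance, and by monotonicity this distance never increases. We may therefore assume Riemann data. In part (a), reflection also allows us to assume $\theta\ge0$, so that $V=V(\theta)\ge0$.

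### 6.1 The phase function

Put $y_0=e^\theta$ and
$$I(y)=1/y-y+V\log\Theta(y)+c(\theta)\log y.$$
The definitions of $V$, $c$ and $\sigma$ give $I(y_0e^{-z})=I(y_0)+\sigma^3z^3/3+O(z^4)$. With $p$ ranging over $q^{\mathbb Z+1/2}$,
$$\begin{aligned}yI'(y)&=c(\theta)-y-\frac1y+V\sum_p\Big(\mathbf 1_{p>1}-\frac p{y+p}\Big)\\&=-(y-y_0)^2\Big[\frac1{y_0^2y}+V\sum_p\frac p{(y_0+p)^2(y+p)}\Big].\end{aligned}\tag{12}$$
The second line follows by subtracting the linear Taylor polynomial at $y_0$, which vanishes. It shows that $\sigma>0$. Since $\sigma$ is even, $V$ is strictly increasing on $\mathbb R$. The vanishing of the linear coefficient also gives $1=y_0^{-2}+V\sum_p p/(y_0+p)^2$.

Let $y=Re^{\mathrm i\tau}$ with $R<y_0$ and $0<\tau<\pi$. The first line of (12) yields
$$-\partial_\tau\operatorname{Re}I=R\sin\tau\Big[-1+R^{-2}+V\sum_p\frac p{|y+p|^2}\Big]\ge R(R^{-2}-y_0^{-2})\sin\tau.$$
Hence
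$$\operatorname{Re}I(Re^{\mathrm i\tau})-I(R)\le-R(R^{-2}-y_0^{-2})(1-\cos\tau).\tag{13}$$

Now let $y=R+\mathrm ib$ with $R>y_0$ and $b>0$. Each ratio $(y-y_0)/(y+p)$ with $p\ge0$ has argument in $(0,\pi/2)$. So every term of $-I'$ in the second line of (12) has nonnegative imaginary part. Keeping only the first term,
$$\partial_b\operatorname{Re}I\ge y_0^{-2}\operatorname{Im}\big[(1-y_0/y)^2\big]\ge(y_0^{-1}-R^{-1})\frac{2b}{R^2+b^2}.$$
Hence
$$\operatorname{Re}I(R+\mathrm ib)-I(R)\ge(y_0^{-1}-R^{-1})\log(1+b^2/R^2).\tag{14}$$

### 6.2 Convergence of the kernel

Put $\Delta=\sigma t^{1/3}$ and $x=\lceil Vt\rceil$. We treat four cases, each with an associated function $J$.

| Case | Parameters | $J(z)$ | Limit kernel |
|---|---|---|---|
| (i) | $\theta_L<\theta<\theta_R$ | $1$ | $K_{\rm Ai}$ |
| (ii) | $\theta_L=\theta<\theta_R$ | $1/z$ | $K_{\rm Ai}+\phi_0\otimes{\rm Ai}$ |
| (iii) | $\theta_L<\theta=\theta_R$ | $z$ | $K_{\rm Ai}+{\rm Ai}\otimes\phi_0$ |
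| (iv) | $\theta_L=\theta,\ \theta_R=\theta+\delta/\Delta$ | $(z+\delta)/z$ | $K_{\rm Ai}+\delta\phi_0\otimes\phi_\delta$ |

Fix $a>0$, with $a<\delta$ in case (iv). Move the contours in (3) to $R_1=y_0e^{-a/\Delta}$ and $R_2=y_0e^{a/\Delta}$. For large $t$, the only pole crossed is $u=y_0$ in cases (ii) and (iv), and $v=y_0$ in case (iii).

Write $i=c(\theta)t+\Delta\eta$ and $j=c(\theta)t+\Delta\eta'$, with $\eta,\eta'\ge s$. Parametrize the contours by $u=R_1e^{\mathrm i\tau/\Delta}$ and $v=R_2(1+\mathrm i\tau'/\Delta)$.

The factor $|\Theta(u)/\Theta(v)|^{x-Vt}$ is bounded, since $0\le x-Vt<1$ and $|\Theta(v)|\ge(q;q)_\infty$. The contours stay at distance at least $C^{-1}\Delta^{-1}$ from each other and from $\alpha$ and $1/\gamma$. Therefore
$$\left|\frac{(1-\gamma u)(1-\alpha/v)}{(1-\gamma v)(1-\alpha/u)}\right|\le C(1+\Delta|u-v|)^2.$$
The remaining $q$-Pochhammer factors are bounded, and their ratio tends to one for fixed $\tau,\tau'$.

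By (13) and (14), the integrand of $\Delta y_0^{j-i}K(i,j)$ with respect to $d\tau\,d\tau'$ is at most
$$Ce^{-a(\eta+\eta')}(1+|\tau|+|\tau'|)^2\,e^{-c_1\tau^2}\,(1+\tau'^2/\Delta^2)^{-c_1\Delta^2}$$
for some $c_1>0$. Here the factor $|v/R_2|^{\Delta|s|}$ has been absorbed into the last term. That term decreases with $\Delta$, so we have an integrable majorant. The same estimates bound a residue at $u=y_0$ by $Ce^{-a\eta'}$, and a residue at $v=y_0$ by $Ce^{-a\eta}$.

Substitute $u=y_0e^{-z/\Delta}$ and $v=y_0e^{-w/\Delta}$, apply dominated convergence, and recombine the residues. This gives
$$\Delta y_0^{j-i}K(i,j)\to\frac1{(2\pi\mathrm i)^2}\iint\frac{e^{z^3/3-\eta z}}{e^{w^3/3-\eta'w}}\,\frac{J(z)}{J(w)}\,\frac{dz\,dw}{z-w}.$$
The contours are the upward Airy contours, with $z$ to the right of $w$. A pole of $J$ lies to the right of both contours, and a zero of $J$ lies to the left of both. In the four cases, respectively,
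$$\frac{J(z)/J(w)-1}{z-w}=0,\qquad-\frac1z,\qquad\frac1w,\qquad-\frac{\delta}{z(w+\delta)}.$$
This identifies the limit kernels in the table. By Hadamard's inequality and the exponential bounds, $\mathbb P(\max\mathcal X\le c(\theta)t+\Delta s)$ converges to the corresponding Fredholm determinant.

For $X^*=\max\mathcal X$ and real $y$,
$$\frac1{(-q^{y-X^*};q)_\infty}\le\prod_{k\in\mathcal X}\frac1{1+q^{y-k}}\le\frac1{1+q^{y-X^*}}.$$
Both bounds are fixed distribution functions of $y-X^*$. Since $\Delta\to\infty$, formula (4) shows that $h_x(t)+G$ and $X^*$ have the same scaling limit. In cases (i)–(iii) the law of $G$ is fixed. Now (F1) proves the first two assertions of (a).

### 6.3 Equilibrium

In case (iv), $G/\Delta$ converges to an exponential variable of rate $\delta$. Dividing characteristic functions shows that $X_t^\delta=(h_x(t)-c(\theta)t)/\Delta$ converges in law to $F^\delta$.

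Let $X_t$ be the same quantity in equilibrium. Increasing $\theta_R$ lowers the initial heights, so we can couple the processes with $X_t\ge X_t^\delta$. Stationarity gives $\mathbb Eh_x(t)=2t\cosh\theta-x\varrho(\theta)$, and hence $\mathbb EX_t\to0$. Since $|x-\lfloor Vt\rfloor|\le1$, (F3) shows that $X_t$ is bounded in $L^2$.

Every subsequential limit of $X_t$ therefore has mean zero and stochastically dominates each $F^\delta$. By (F2), it dominates $F_{\rm BR}$, which also has mean zero. Two stochastically ordered laws with the same finite mean coincide. This completes (a).

### 6.4 Shocks

Let $x=\lfloor vt\rfloor$. Run the wall without walkers, starting from $g_x=0$ and $g_i=-\infty$ for $i\ne x$. Let $\chi$ and $(\chi_i)$ be independent variables with distribution function $\Phi$, and put
$$\mathcal M(h)=\sup_i\big(h_i+g_i(t)+\chi_i\big).$$
Apply Lemma 5 to the heights $m-h_i$, for each $m\in\mathbb Z$. It says that, conditionally on the initial configuration $h$, the variable $\mathcal M(h)$ has the law of $h_x(t)+\chi$.

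Couple equilibrium initial configurations $h^L$ and $h^R$ independently over sites, with $\omega_i^L\ge\omega_i^R$ and $h_0^L=h_0^R=0$. Then $h^L\vee h^R$ has law $\mu^{L,R}$, and
$$\mathcal M(h^L\vee h^R)=\mathcal M(h^L)\vee\mathcal M(h^R).$$
For $\bullet\in\{L,R\}$, let $y_\bullet=x-\lfloor V(\theta_\bullet)t\rfloor$. Translation invariance, (F3) and the conditional identity above give
$$\mathcal M(h^\bullet)=h^\bullet_{y_\bullet}+c(\theta_\bullet)t+O_{\mathbb P}(t^{1/3}).$$

Cauchy's mean value theorem and the monotonicity of $V$ give $V(\theta_R)<v<V(\theta_L)$. Thus $y_L<0<y_R$ for large $t$, and $h^L_{y_L}$ and $h^R_{y_R}$ are independent sums of i.i.d. increments. The mean of $h^\bullet_{y_\bullet}+c(\theta_\bullet)t$ is $(2\cosh\theta_\bullet-v\varrho(\theta_\bullet))t+O(1)$. By the choice of $v$, the two leading coefficients agree. The central limit theorem proves (b). ∎
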